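\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\del}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arcsinh}{arcsinh}

\begin{document}
\title[Toric Einstein metrics on the $4$-ball]
{Toric Einstein metrics on the $4$-ball\\ with prescribed conformal infinity}
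\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem at infinity for toric Einstein metrics on the
$4$-ball. Every smooth conformal structure on $S^3$ invariant under the
standard $2$-torus is the conformal infinity of a complete invariant Einstein
metric, whatever the sign of its Yamabe constant.

The main analytic step uses no symmetry. We show that a Poincar\'e--Einstein
$4$-manifold has a collar on which it is controlled by its conformal infinity
alone, with no hypothesis on its topology, curvature or Yamabe constant. We
then show that toric metrics cannot develop cusps behind this collar. The
collar estimate also gives compactness of the Einstein fillings of the ball
over conformal structures of positive Yamabe type.
\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns the existence of complete Einstein metrics on the $4$-ball
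which induce a given conformal structure on the sphere at infinity. Such
\emph{Poincar\'e--Einstein} metrics generalize the hyperbolic metric, whose
conformal infinity is the round sphere. We treat the toric case, in which the
data are invariant under the $2$-torus $\T$ of diagonal unitary matrices acting
on the unit ball $B^4\subset\C^2$.

Two lines of work meet in this problem. The first is the construction of
examples from special geometry. Pedersen~\cite{Ped} filled the Berger spheres
with selfdual metrics, and Calderbank and Singer~\cite{CS} found large families
of selfdual toric examples. Apostolov, Calderbank and Gauduchon~\cite{ACG},
extending examples of Bryant~\cite{Bry}, obtained toric Poincar\'e--Einstein
metrics on the ball by conformally rescaling Bach-flat ambitoric K\"ahler
metrics. Further conformally K\"ahler examples are studied by M.~Li and
H.~Liu~\cite{LL}. In each case one half of the Weyl tensor is degenerate, and
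the conformal infinity cannot be prescribed freely. An ambitoric Einstein
metric depends on finitely many parameters, whereas a toric conformal structure
on $S^3$ depends on two functions of one variable. (For recent work on compact
toric Einstein $4$-manifolds, see M.~Li and S.~Sun~\cite{LS}.)

The second line is the general existence theory. Graham and Lee~\cite{GL}
filled every conformal structure close to the round one, and Biquard~\cite{Biq}
and Lee~\cite{Lee2} developed the deformation theory. Far from the round sphere
there can be obstructions: Gursky and Han~\cite{GH} found conformal structures
on $S^7$ with no filling on the ball. In dimension four,
Anderson~\cite{And2,And3} introduced a degree theory for the map sending an
Einstein metric to its conformal infinity. It requires compactness, which might
fail by degeneration near the boundary, by orbifold bubbling, or by the
formation of cusps. A positive Yamabe constant excludes cusps, and
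in~\cite{And2} Anderson states compactness and existence on the ball in that
case. The later compactness theorems of Chang, Ge and Qing~\cite{CG,CGQ} also
assume a positive Yamabe constant, and control the boundary under further
hypotheses on the fillings. When the Yamabe constant is negative, the volume
bound which prevents collapse is lost, and cusps do form on other
$4$-manifolds~\cite{And2}.

Our main result, Theorem~\ref{thm:main}, is that \emph{every smooth toric
conformal structure on $S^3$ is the conformal infinity of a toric
Poincar\'e--Einstein metric on $B^4$}. It has no curvature, smallness or
stability hypothesis. We use Anderson's degree argument, together with two new
ingredients.

The first is a boundary estimate for arbitrary Poincar\'e--Einstein
$4$-manifolds, Theorem~\ref{thm:collar}. Each interior point determines a
\emph{visual metric} in the conformal class at infinity. Dutta and
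Javaheri~\cite{DJ} and G.~Li, Qing and Shi~\cite{LQS} used such metrics as test
metrics for the Yamabe functional, and so bounded volume ratios below by the
Yamabe constant. We localize their idea. When the point is near infinity its
visual metric concentrates, and so detects the Euclidean Sobolev constant in
place of the Yamabe constant. There is only enough volume for one point of
concentration, and this forces the filling to be almost hyperbolic, with a
power rate.

The second ingredient is a linear isoperimetric inequality on the orbit space
of a toric Einstein metric, far from its axes. Since the orbit space is simply
connected, this inequality leaves no room for a cusp.

The same argument gives a proof of Anderson's statement for positive Yamabe
constant which does not use the boundary estimates of~\cite{And2}. We include it
in Theorem~\ref{thm:main}. We make no claim about uniqueness of fillings.

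\medbreak

The paper is arranged as follows. Section~\ref{s:visual} fixes notation and
derives the differential inequality for visual metrics, and
section~\ref{s:collar} proves the boundary estimate. In section~\ref{s:toric}
we turn to toric metrics and rule out cusps. Compactness and existence are
established in section~\ref{s:exist}, which ends with some examples.

\section{Poincar\'e--Einstein metrics and visual metrics}\label{s:visual}

\subsection{Conformal infinity}

Let $X$ be a compact connected $4$-manifold with connected boundary $M$. A
metric $g$ on its interior is \emph{Poincar\'e--Einstein} if $\Ric=-3g$ and
$x^2g$ extends to a smooth metric on $X$, where $x$ is a defining function for
$M$. The conformal class of the induced metric on $M$ is the \emph{conformal
infinity}. Each metric $\gamma$ in this class determines a \emph{geodesic}
defining function $x$ near $M$, for which
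\[
g=x^{-2}(dx^2+\gamma_x),\qquad \gamma_x=\gamma-x^2P_\gamma+O(x^3).
\]
Here $P_\gamma$ is the Schouten tensor~\cite{GL}. We write $R_\gamma$ for the
scalar curvature, and take $\Delta=\tr\nabla^2$. Then $r=-\log x$ satisfies
\begin{equation}\label{lapr}
|\nabla r|=1,\qquad \Delta r=3+\tfrac14R_\gamma x^2+O(x^3).
\end{equation}
These expansions hold for each fixed $g$, in a neighbourhood of $M$ whose size
is not controlled. Our model for a uniform estimate is the metric
\[
g_\gamma=x^{-2}(dx^2+\gamma).
\]

Let $d_p$ be the distance from an interior point $p$. By the comparison
theorems, $\Delta d_p\le3\coth d_p$, and the ratio of $\Vol B(p,s)$ to the
volume of a hyperbolic ball of radius $s$ decreases with $s$. We denote its
limit by $\theta(p)\le1$.

\subsection{Visual metrics}

Near $M$ the level sets of $r$ have second fundamental form $1+O(x^2)$. A
geodesic from $p$ therefore crosses them at an angle $O(x)$ to $\nabla r$.
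Hence $d_p-r$ is Lipschitz with respect to $x^2g$, and extends to $M$
(cf.~\cite{DJ,LQS}).

\begin{defn}
For $\xi\in M$, let
\[
b_p(\xi)=\lim_{q\to\xi}\bigl(d_p(q)-r(q)\bigr)-\log2,\qquad
\ph_p=e^{-b_p/2}.
\]
The \emph{visual metric} of $p$ is $\ph_p^4\gamma$, and its \emph{scale} is
\[
\lambda(p)=\min_M e^{b_p}=(\max_M\ph_p)^{-2}.
\]
\end{defn}

In hyperbolic space every visual metric is a unit round metric. In general
$|b_p-b_q|\le d(p,q)$, so $\log\lambda$ is $1$-Lipschitz. Taking a limit of
minimizing geodesics gives, for each $\xi\in M$, a unit speed ray $c$ from $p$
to $\xi$ with
\begin{equation}\label{ray}
b_{c(s)}(\xi)=b_p(\xi)-s.
\end{equation}

The following is a pointwise form of the inequality in~\cite{DJ,LQS}.

\begin{lemma}\label{l:sub}
The positive Lipschitz function $\ph=\ph_p$ satisfies
\begin{equation}\label{sub}
\int_M\ph^6=2\pi^2\theta(p),\qquad
-8\Delta_\gamma\ph+R_\gamma\ph\le6\ph^5\quad\text{weakly}.
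\end{equation}
\end{lemma}

\begin{proof}
As $s\to\infty$, the volume of $B(p,s)$ is asymptotic to
$\frac1{24}e^{3s}\int_Me^{-3b_p}$, and that of the hyperbolic ball to
$\frac1{24}e^{3s}\cdot2\pi^2$. This gives the first formula.

It suffices to prove the inequality in the viscosity sense. Let $\psi$ be
smooth, with $\psi\le b_p$ and equality only at $\xi$. We must show that
$\gamma'=e^{-2\psi}\gamma$ has $R_{\gamma'}(\xi)\le6$. Let $x'=e^{-r'}$ be the
geodesic defining function of $\gamma'$, and put $u=d_p-r'-\log2$. This
function is nonincreasing along the outward gradient lines of $r'$, and has
boundary value $b_p-\psi$. Thus $u\ge0$ near $M$.

Let $q_j\to\xi$, and let $y_j$ be the last point at which a minimizing geodesic
from $p$ to $q_j$ crosses a fixed large level of $r'$. Then
$0\le u(y_j)\le u(q_j)\to0$, so $u$ vanishes at a limit point of the $y_j$. It
therefore vanishes along the outward gradient line from that point, which must
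end at $\xi$. Along this line $r'+\log2$ touches $d_p$ from below, so
\[
\Delta r'\le3\coth d_p=3+\tfrac32x'^2+O(x'^4).
\]
Comparison with~\eqref{lapr} gives $R_{\gamma'}(\xi)\le6$.
\end{proof}

\section{Uniform control near infinity}\label{s:collar}

Fix a set $\cK$ of metrics on $M$ which is compact in the $C^\infty$ topology.
Throughout this section $g$ is a Poincar\'e--Einstein metric, on any $X$, whose
conformal infinity contains some $\gamma\in\cK$. All constants, including those
implicit in the notation $O(\cdot)$, depend only on $\cK$ and on the number of
derivatives taken. The exponent $\delta>0$ is decreased finitely many times.

\subsection{Concentration of visual metrics}

We use the sharp Sobolev inequality on $\R^3$,
\begin{equation}\label{sob}
6(2\pi^2)^{2/3}\|w\|_6^2\le8\int|\nabla w|^2.
\end{equation}
Its extremals are the multiples of the functions
\[
U(y)=\bigl(2\ell/(\ell^2+|y-y_0|^2)\bigr)^{1/2},\qquad \ell>0,\ y_0\in\R^3,
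\]
for which $U^4dy^2$ is a unit round metric. They satisfy
\begin{equation}\label{bubble}
\int U^6=2\pi^2,\qquad\int U^8=\pi^2(\max U)^2.
\end{equation}
By a theorem of Bianchi and Egnell~\cite{BE}, the difference of the two sides
of~\eqref{sob} is at least a constant times the squared $L^6$ distance from $w$
to the set of extremals.

\begin{lemma}\label{l:conc}
There are $s_0,A>0$ such that if $s\le s_0$ and $\ph_p(\xi)^2>A/s$, then
$\int_{B(\xi,s)}\ph_p^6>\pi^2$.
\end{lemma}

\begin{proof}
Rescale $B(\xi,s)$ to unit size and multiply $\ph_p$ by $s^{1/2}$. This
preserves the inequality in~\eqref{sub} and the integral of $\ph^6$. For small
$s_0$ the rescaled ball is as close as we wish to a Euclidean ball. Assuming
that $\int\ph^6\le\pi^2$ on it, we must bound $\ph(\xi)$.

Test~\eqref{sub} against $\chi^2\ph^2$, where $\chi$ is a cutoff function, and
put $w=\chi\ph^{3/2}$. For each $\eps>0$ we obtain
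\[
\bigl(\tfrac89-\eps\bigr)\,8\int|\nabla w|^2\le6\int\ph^4w^2+C_\eps
\le6(\pi^2)^{2/3}\|w\|_6^2+C_\eps.
\]
Since $\frac89>2^{-2/3}$, inequality~\eqref{sob} bounds $\|w\|_6$. Thus $\ph$
is bounded in $L^9$ on the ball of radius $\frac12$, and $\ph^4$ is bounded
there in $L^{9/4}$. As $\frac94>\frac32$, the local maximum principle bounds
$\ph(\xi)$.
\end{proof}

The total volume is at most $2\pi^2$, so this concentration cannot occur in two
disjoint balls. We now apply this fact at a well chosen point of $X$.

\begin{lemma}\label{l:two}
For every $p$ and all distinct $\xi,\eta\in M$,
\[
\ph_p(\xi)\,\ph_p(\eta)\le C/d_\gamma(\xi,\eta).
\]
\end{lemma}

\begin{proof}
Suppose $b_p(\eta)\ge b_p(\xi)$. Move along the ray from $p$ to $\eta$ through
a distance $\frac12(b_p(\eta)-b_p(\xi))$, reaching a point $q$.
By~\eqref{ray} and the Lipschitz property, both $b_q(\xi)$ and $b_q(\eta)$ are
at most $\frac12(b_p(\xi)+b_p(\eta))$. Hence $\ph_q(\xi)^2$ and $\ph_q(\eta)^2$
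are both at least $\ph_p(\xi)\ph_p(\eta)$.

Let $s=\min\{s_0,\frac12d_\gamma(\xi,\eta)\}$. If
$\ph_p(\xi)\ph_p(\eta)>A/s$, then Lemma~\ref{l:conc} gives
$\int_M\ph_q^6>2\pi^2$, contrary to~\eqref{sub}.
\end{proof}

\begin{lemma}\label{l:bubble}
If $\lambda=\lambda(p)$ is sufficiently small, then
\[
1-\theta(p)\le C\lambda^{1/2},\qquad
\int_M\ph_p^8\le\pi^2\lambda^{-1}(1+C\lambda^\delta).
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a maximum point of $\ph=\ph_p$. Lemma~\ref{l:conc} gives
$\theta=\theta(p)>\frac12$, and Lemma~\ref{l:two} gives
\begin{equation}\label{tail}
\ph(\eta)\le C\lambda^{1/2}/d_\gamma(\xi,\eta).
\end{equation}
Choose a cutoff $\chi$ equal to $1$ on $B(\xi,\lambda^{1/2})$ and supported in
$B(\xi,2\lambda^{1/2})$, with $|\nabla\chi|\le C\lambda^{-1/2}$.
By~\eqref{tail},
\[
\int_M(1-\chi^6)\ph^6\le C\lambda^{3/2},\qquad
\int_M(\chi^2+|\nabla\chi|^2)\ph^2\le C\lambda^{1/2}.
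\]
Regard $w=\chi\ph$ as a function on $\R^3$, using normal coordinates at $\xi$.
The metric is Euclidean on its support up to a factor $1+O(\lambda)$.
Testing~\eqref{sub} against $\chi^2\ph$, we find
\[
8\int|\nabla w|^2\le12\pi^2\theta+C\lambda^{1/2},\qquad
\int w^6=2\pi^2\theta+O(\lambda).
\]
Now~\eqref{sob} yields $\theta^{1/3}\le\theta+C\lambda^{1/2}$. Since
$\theta>\frac12$, the first assertion follows.

The two sides of~\eqref{sob} therefore differ by $O(\lambda^{1/2})$.
By~\cite{BE}, $\|w-U\|_6\le C\lambda^{1/4}$ for one of the functions $U$ above.
If $\max w\le(1-\eps)\max U$, then $U-w\ge\frac\eps2\max U$ on a ball of radius
$c\,\eps^{1/2}\ell$, whence $\|w-U\|_6\ge c\,\eps^{5/4}$. It follows that
$\max U\le\lambda^{-1/2}(1+C\lambda^{1/5})$. Consequently
\[
\int w^8\le\int U^8+C\lambda^{-1}\|w-U\|_6
\le\pi^2\lambda^{-1}(1+C\lambda^{1/5}),
\]
by~\eqref{bubble}. Finally, $\int_M\ph^8$ and $\int w^8$ differ by $O(1)$.
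\end{proof}

\subsection{Decay of the Weyl tensor}

\begin{lemma}\label{l:weyl}
Where $\lambda$ is sufficiently small, the injectivity radius of $g$ is bounded
below and $|\nabla^kW|\le C_k\lambda^\delta$ for every $k$.
\end{lemma}

\begin{proof}
Since $\log\lambda$ is $1$-Lipschitz, Lemma~\ref{l:bubble} shows that $\theta$
is close to $1$ throughout $B(p,10)$. Thus all small balls centred there have
almost Euclidean volume. Anderson's theorem~\cite[Theorem~3.2]{And1} gives a
lower bound for the harmonic radius on $B(p,5)$. As $g$ is Einstein, its
curvature and all derivatives are bounded there, and its injectivity radius is
bounded below.

For an Einstein metric, Gray's expansion~\cite{Gray} shows that the volume of
$B(p,s)$ is that of the hyperbolic ball multiplied by
\[
1-c\,|W(p)|^2s^4+O(s^6),\qquad c>0.
\]
This ratio is at least $\theta(p)$, so
$|W(p)|^2\le C(\lambda^{1/2}s^{-4}+s^2)$ for small $s$. Taking
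$s=\lambda^{1/12}$ gives $|W|\le C\lambda^{1/12}$. The estimates for
derivatives follow from the elliptic equation $\Delta W=\Rm*W$.
\end{proof}

\subsection{The eigenfunction of Lee}

Curvature decay does not by itself relate the metric to $\gamma$. For this we
use the unique solution $v$ of
\[
\Delta v=4v,\qquad xv\to1\ \text{ at }M,
\]
introduced by Lee~\cite{Lee1}. It is positive, $1/v$ is a $C^3$ defining
function, and $v^2-|\nabla v|^2$ has boundary value $R_\gamma/6$. Choose $a>0$
with $R_\gamma\ge-6a^2$ for all $\gamma\in\cK$, and set
\[
Q=v^2+a^2-|\nabla v|^2,\qquad E=\nabla^2v-vg.
\]
Bochner's formula gives $\Delta Q=-2|E|^2$. Hence $Q\ge0$ by the maximum
principle, which means that $\arcsinh(v/a)$ is $1$-Lipschitz.

\begin{lemma}\label{l:lee}
We have $\lambda\le1/v$ everywhere. Where $\lambda$ is sufficiently small,
\[
2\lambda v=1+O(\lambda^\delta),\qquad |\nabla v|=v\bigl(1+O(\lambda^\delta)\bigr),
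\qquad |E|\le C\lambda^\delta v.
\]
\end{lemma}

\begin{proof}
Fix $p$, write $\lambda=\lambda(p)$, and let $w=\lambda^{-1}\cosh d_p-v$. Then
$\Delta w\le4w$ weakly, and $xw$ has boundary value
$\lambda^{-1}e^{b_p}-1\ge0$. The maximum principle gives $w\ge0$. Evaluating at
$p$ proves the first assertion.

Put $I(s)=\sinh^{-3}s\int_{\del B(p,s)}w$. Since $w\ge0$, Bishop's comparison
of volume elements and the divergence theorem give
\[
I'(s)\le4\sinh^{-3}s\int_0^sI(s')\sinh^3s'\,ds'
\]
in the sense of distributions. The function $\cosh s$ solves the corresponding
equation, so $I(s)\le2\pi^2w(p)\cosh s$. Integrate this to estimate
$\int_{B(p,s)}w$, and compare the coefficients of $e^{4s}$ as $s\to\infty$. We
obtain
\[
\int_M(\lambda^{-1}\ph_p^6-\ph_p^8)\le2\pi^2\bigl(\lambda^{-1}-v(p)\bigr).
\]
By~\eqref{sub} and Lemma~\ref{l:bubble}, for small $\lambda$ this implies
\begin{equation}\label{vupper}
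v(p)\le\frac{1-\theta(p)}\lambda+\frac1{2\pi^2}\int_M\ph_p^8
\le\frac{1+C\lambda^\delta}{2\lambda}.
\end{equation}

Next let $c$ be the ray from $p$ to a minimum point of $b_p$, and let
\[
j(s)=\arcsinh\bigl(v(c(s))/a\bigr)-s+\log(a\lambda).
\]
This function is nonincreasing. It tends to $0$, because
$e^sx(c(s))\to2\lambda$ by the definition of $b_p$. Thus $j\ge0$, and
$j(0)\ge0$ gives $2\lambda v(p)\ge1-a^2\lambda^2$. On the other
hand,~\eqref{vupper} gives $j(0)\le C\lambda^\delta$. Hence
$-j'(s)\le C\lambda^\delta$ for some $s\in[0,1]$, and at that point
$Q\le C\lambda^\delta v^2$.

The geometry of $B(p,5)$ is bounded, by Lemma~\ref{l:weyl}. So all derivatives
of $v/v(p)$, and therefore of $Q/v(p)^2$, are bounded on $B(p,4)$. Since $Q$ is
nonnegative and superharmonic, the weak Harnack inequality gives
\[
\int_{B(p,2)}Q\le C\lambda^\delta v(p)^2.
\]
By interpolation, $Q/v(p)^2$ is $O(\lambda^{\delta/2})$ in $C^2(B(p,1))$. The
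remaining estimates follow, since $2|E|^2=-\Delta Q$.
\end{proof}

\subsection{The uniform collar}

\begin{thm}\label{thm:collar}
Let $\cK$ be a $C^\infty$-compact set of metrics on a closed connected
$3$-manifold $M$. There are positive constants $x_0,\delta,C_k$ with the
following property. For every Poincar\'e--Einstein $4$-manifold $(X,g)$ whose
conformal infinity contains some $\gamma\in\cK$, there is a diffeomorphism $F$
from $M\times(0,x_0]$ onto a neighbourhood of infinity, extending continuously
by the identity on $M$, such that
\[
|\nabla^k(F^*g-g_\gamma)|\le C_kx^\delta\qquad(k\ge0).
\]
Here norms and derivatives are those of $g_\gamma$. If a compact group acts on
$X$ preserving $g$ and $\gamma$, then $F$ may be chosen equivariant.
\end{thm}

\begin{proof}
By Lemma~\ref{l:lee}, there is a uniform $x_1>0$ such that the preceding
estimates hold on $\{v\ge1/x_1\}$. In particular $v$ has no critical points
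there. Its gradient lines reach $M$ transversally, since $1/v$ is a $C^3$
defining function. They define a diffeomorphism
\[
\Psi\colon M\times(0,x_1]\to\{v\ge1/x_1\},\qquad v\circ\Psi=1/x,
\]
which extends by the identity on $M$. In these coordinates
$x^2\Psi^*g=N^2dx^2+\sigma_x$, where $\sigma_x$ is a family of metrics on $M$
tending to $\gamma$, and $N=v/|\nabla v|=1+O(x^\delta)$.

The metric $h=v^2\sigma$ on the level sets satisfies
\[
\del_vh=\frac{2\nabla^2v}{|\nabla v|^2}=\frac2v\bigl(1+O(v^{-\delta})\bigr)h.
\]
So $\del_v\sigma=O(v^{-1-\delta})\sigma$. Integrating from infinity, we obtain
\begin{equation}\label{C0}
\Psi^*g=\bigl(1+O(x^\delta)\bigr)g_\gamma.
\end{equation}

It remains to smooth $\Psi$. By Lemma~\ref{l:weyl}, balls of a fixed small
radius in $g$ are hyperbolic, in normal coordinates, up to an error
$O(x^\delta)$ in every $C^k$ norm. The same is true of $g_\gamma$. A map of a
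hyperbolic ball which changes distances by at most $\eps$ lies within $C\eps$
of an isometry. Thus~\eqref{C0} shows that on each such ball, $\Psi$ is within
distance $O(x^\delta)$ of a smooth map $F_i$ for which $F_i^*g-g_\gamma$ is
$O(x^\delta)$ in every $C^k$ norm.

Hyperbolic isometries which are uniformly close on a ball are close in $C^k$.
Hence the $F_i$ agree on overlaps up to $O(x^\delta)$ in $C^k$. Take a covering
of bounded multiplicity and a partition of unity with bounded derivatives, and
let $F$ be the Riemannian centre of mass of the $F_i$. It satisfies the
required estimates, and lies within $O(x^\delta)$ of $\Psi$. It is injective on
balls of a fixed radius, so after reducing $x_1$ to a uniform $x_0$ it is a
diffeomorphism onto a neighbourhood of infinity.

If a compact group acts, then $\Psi$ is equivariant. All conjugates of $F$
therefore have the same properties, and we replace $F$ by their centre of mass.
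\end{proof}

\begin{defn}
The image of $F$ is the \emph{collar}, and the closure of its complement is the
\emph{core}. The \emph{depth} $D(p)$ of a point is its distance from the
collar.
\end{defn}

The boundary of the core has bounded geometry. For an Einstein metric the
Gauss--Bonnet integrand is a positive multiple of $|\Rm|^2$, which in our case
is bounded below. Therefore, when $X=B^4$,
\begin{equation}\label{energy}
\Vol(\mathrm{core})+\int_{\mathrm{core}}|\Rm|^2\le C.
\end{equation}

\section{Toric Einstein metrics and the absence of cusps}\label{s:toric}

In this section $X=B^4$, and both $g$ and $\gamma\in\cK$ are invariant under
$\T$. Let $K_1,K_2$ generate the rotations of the two coordinates, with period
$2\pi$. Their zero sets are two discs, the \emph{axes}, each of which meets
$S^3$. The action is free elsewhere. Our aim is to bound the depth uniformly.

\subsection{The depth of the axes}

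\begin{lemma}\label{l:axes}
The depth is uniformly bounded on the axes.
\end{lemma}

\begin{proof}
A Killing field $K$ satisfies $\Delta|K|^2=2|\nabla K|^2+6|K|^2$. Since $F$ is
equivariant, $|K_i|$ is bounded on the boundary of the core, and hence on the
whole core. Comparing $|K_i|^2$ with the supersolution $\cosh d_p$ on
$B(p,D(p))$, we obtain
\begin{equation}\label{short}
|K_i|^2(p)\le C/\cosh D(p)\qquad\text{on the core}.
\end{equation}

We use the $\eps$-regularity theorem of Cheeger and
Tian~\cite[Theorem~0.8]{CT}, which requires no lower bound on volume. It
provides constants $\eps_0,C_0$ such that, in a complete $4$-manifold with
$\Ric=-3g$,
\[
\int_{B(p,1)}|\Rm|^2\le\eps_0\quad\Longrightarrow\quad
\sup_{B(p,1/2)}|\Rm|\le C_0.
\]

The zero set of $K_i$ is connected and meets the collar. If it reaches depth
$D_0+3m$, where $D_0>1$, it contains points of depths $D_0,D_0+3,\ldots,D_0+3m$.
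The unit balls about these points are disjoint. By~\eqref{energy}, for a
sufficiently large uniform $m$, the theorem applies at one of them, say $p$.
Now $K_i$ vanishes at $p$ and rotates the normal plane to the axis with unit
speed. It is a Jacobi field along each geodesic through $p$, so the curvature
bound gives $|K_i|\ge c$ somewhere in $B(p,\frac12)$. For large $D_0$ this
contradicts~\eqref{short}.
\end{proof}

\subsection{The equations on the orbit space}

Let $\Sigma$ be the space of free orbits in the open ball. It is diffeomorphic
to an open disc. The functions $*(K_1^\flat\wedge K_2^\flat\wedge dK_i^\flat)$
are constant because $g$ is Einstein, and they vanish on the axes. Hence the
distribution orthogonal to the orbits is integrable~\cite{Car}, and in suitable
angular coordinates
\[
g=g_\Sigma+\sum_{i,j}\bH_{ij}\,dt_i\,dt_j,\qquad \bH_{ij}=g(K_i,K_j).
\]
Put
\[
\rho=(\det\bH)^{1/2},\qquad f=\tfrac12\log\rho,\qquad\Phi=\bH/\rho.
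\]
We regard $\Phi$ as a map to the space of positive symmetric matrices of
determinant one. With the metric $\frac14\tr(\Phi^{-1}d\Phi)^2$, this space is
a hyperbolic plane of curvature $-2$. Let $T$ be the pullback of this metric,
and set
\[
e=\tr T,\qquad y=|\nabla f|^2,\qquad \tau=T(\nabla f,\nabla f)^{1/2}.
\]

On invariant functions the Laplacian of $g$ is
$\Delta=\Delta_\Sigma+2\langle\nabla f,\nabla\,\cdot\,\rangle$. The components
of the Einstein equation along the orbits say that $\Delta f=3$ and that $\Phi$
is a harmonic map with respect to $g$. The components along $\Sigma$ are
\[
\kappa g_\Sigma-2\nabla^2f-2\,df\otimes df-T=-3g_\Sigma,
\]
where $\kappa$ is the Gauss curvature of $g_\Sigma$. Taking the trace, and then
evaluating on $\nabla f$, we find
\begin{equation}\label{toric}
\begin{gathered}
\Delta_\Sigma f=3-2y,\qquad\kappa=\tfrac12e-y,\\
\langle\nabla y,\nabla f\rangle=3y(1-y)+\tfrac12ey-\tau^2.
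\end{gathered}
\end{equation}

\begin{lemma}\label{l:grad}
For each $\eta>0$ there is $L$ such that $e\le3+\eta$ and
$y\le\frac32+\eta$ at all points whose distance from the axes is at least $L$.
\end{lemma}

\begin{proof}
Let $e_1,e_2$ be an orthonormal frame tangent to an orbit, and let $B$ be the
second fundamental form of the orbit. Then
$\nabla d\Phi(e_i,e_j)=-d\Phi(B(e_i,e_j))$. Since
$B(K_i,K_j)=-\frac12\nabla\bH_{ij}$, the tracefree part $B_0$ satisfies
$\sum_{i,j}B_0(e_i,e_j)^\flat\otimes B_0(e_i,e_j)^\flat=T$. Hence
$|\nabla d\Phi|^2\ge|T|^2$. The Bochner formula for $\Phi$ now gives
\[
\tfrac12\Delta e=|\nabla d\Phi|^2-3e+2(e^2-|T|^2)\ge e^2-3e.
\]
If $B(p,L)$ misses the axes, apply the maximum principle to
$(L^2-d_p^2)^2e$, using the Laplacian comparison theorem. This gives
$e(p)\le3+C(L^{-1}+L^{-2})$, which is the first estimate.

Follow a gradient line of $f$ backwards, with arclength $s$, in the region
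where $e\le3+\eta$. Since $\tau^2\ge0$ and $\tau^2\le ey$, the last equation
in~\eqref{toric} gives
\[
\frac{dy}{ds}\ge\sqrt y\,\bigl(3y-3-\tfrac12e\bigr)
\ge3\sqrt y\,\bigl(y-\tfrac32-\tfrac16\eta\bigr).
\]
If initially $y>\frac32+\eta$, then $y$ becomes infinite within a distance
depending only on $\eta$. This is impossible sufficiently far from the axes.
\end{proof}

Both constants are sharp: equality holds for a product of two hyperbolic cusps.
In that example $\Phi$ is unbounded. We next show that a bound on $\Phi$ gives
a definite gain.

\subsection{An isoperimetric inequality}

By Lemma~\ref{l:axes}, points of large depth are far from the axes. We regard
$D$ as a function on $\Sigma$.

\begin{lemma}\label{l:div}
There are uniform constants $D_1,\eps,C>0$ and a vector field $Z$ on
$\{D\ge D_1\}\subset\Sigma$ such that, on this set,
\[
|\kappa|\le2,\qquad|Z|\le C,\qquad\dv_\Sigma Z\ge\eps.
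\]
Moreover, $\{D_1\le D\le D_1+1\}$ has uniformly bounded area.
\end{lemma}

\begin{proof}
Choose a uniform $D_0>1$ such that $\{D\ge D_0-1\}$ misses the axes and has
$e\le4$ and $y\le2$. Then $|\kappa|\le2$ there. We first note that
\begin{equation}\label{rho}
\rho\ge c(D')>0\qquad\text{on }\{D_0\le D\le D'\}.
\end{equation}
Indeed, unit balls in the collar have volume bounded below. By Bishop--Gromov,
$\Vol B(p,\frac12)\ge c(D')$ when $D(p)\le D'$. On the other hand, the bounds
on $\kappa$ and $y$ give $\Vol B(p,\frac12)\le C\rho(p)$.

Let $\psi=\tr\Phi$. As a function on the hyperbolic plane, the trace is proper
and has Hessian at least the metric. Since $\Phi$ is harmonic,
$\Delta\psi\ge e$. By~\eqref{short} and~\eqref{rho}, $\psi$ is uniformly
bounded on $\{D=D_0\}$, and therefore on the compact set $\{D\ge D_0\}$. There
the differential of the trace has norm at most some uniform $A\ge1$ along
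$\Phi$. Thus
\[
|\nabla\psi|\le A\sqrt e,\qquad
\Delta_\Sigma\psi\ge e-2A\tau.
\]

Put $\beta=1/(2A^2)$ and
\[
Z=(5-y)\nabla f+\beta\nabla\psi.
\]
This field is uniformly bounded. From~\eqref{toric} we compute
\[
\dv_\Sigma\bigl((5-y)\nabla f\bigr)
=\tau^2+\tfrac12y(3-e)+\tfrac52(3-2y)(2-y).
\]
Since $\tau^2-2A\beta\tau\ge-A^2\beta^2=-\frac12\beta$, it follows that
\[
\dv_\Sigma Z\ge\beta\bigl(e-\tfrac12\bigr)+\tfrac12y(3-e)
+\tfrac52(3-2y)(2-y).
\]

Suppose that $e\le3+\eta$ and $y\le\frac32+\eta$, where $\eta\le\frac12$. If
$e\ge1$, the right side is at least $\frac12\beta-C\eta$. If $e\le1$, its last
two terms have sum at least $1-C\eta$, so it is at least $\frac34-C\eta$.
Choose $\eta$ small in terms of $\beta$, and then choose $D_1\ge D_0$ using
Lemma~\ref{l:grad}. We obtain $\dv_\Sigma Z\ge\frac14\beta$.

The volume element of $g$ is $\rho\,dA\,dt_1\,dt_2$. The final assertion
therefore follows from~\eqref{energy} and~\eqref{rho}.
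\end{proof}

\begin{prop}\label{p:depth}
For $\T$-invariant Poincar\'e--Einstein metrics on $B^4$ with invariant
boundary metric in $\cK$, the depth is uniformly bounded.
\end{prop}

\begin{proof}
Multiply $\dv_\Sigma Z\ge\eps$ by a Lipschitz function of $D$ which vanishes
for $D\le D_1$ and equals $1$ for $D\ge D_1+1$, and integrate by parts.
Lemma~\ref{l:div} gives
\begin{equation}\label{area}
\Area\{D\ge D_1+1\}\le C.
\end{equation}

We claim that the injectivity radius of $\Sigma$ is uniformly bounded below on
$\{D\ge D_1+2\}$. Suppose it is less than $\frac12$ at such a point. Since
$|\kappa|\le2$, there is a simple geodesic loop at that point whose length
$\ell$ is twice the injectivity radius. As $\Sigma$ is simply connected, the
loop bounds a compact disc $\Omega$. The collar lies outside $\Omega$, so every
path from $\Omega$ to the collar crosses the loop. Hence
$\Omega\subset\{D\ge D_1\}$. The loop has only one corner, so Gauss--Bonnet
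and Lemma~\ref{l:div} give
\[
\pi\le\int_\Omega\kappa\le2\Area(\Omega)
\le\frac2\eps\int_\Omega\dv_\Sigma Z\le C\ell.
\]
This proves the claim.

Unit balls centred in $\{D\ge D_1+2\}$ thus have area bounded below. A shortest
path from a deepest point to the collar carries a number of disjoint such balls
proportional to its length, up to an additive constant. By~\eqref{area}, that
length is bounded.
\end{proof}

\section{Compactness and existence}\label{s:exist}

\subsection{The space of fillings}\label{s:local}

Let $\G$ be either $\T$ or the trivial group. A \emph{filling} of a
$\G$-invariant metric $\gamma$ on $S^3$ is a $\G$-invariant
Poincar\'e--Einstein metric on $B^4$ with conformal infinity $[\gamma]$. Two
fillings are identified if they differ by an equivariant isometry inducing the
identity on $S^3$.

Let $C^{2,\alpha}_\delta$ be $x^\delta$ times the H\"older space of the complete
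metric. We say that pairs $(\gamma_j,g_j)$ \emph{converge} to $(\gamma,g)$ if
$\gamma_j\to\gamma$ smoothly and the following holds, after equivariant
diffeomorphisms extending continuously by the identity on $S^3$. The $g_j$
converge smoothly to $g$ on compact sets, and on a collar
$g_j-g_{\gamma_j}\to g-g_\gamma$ in $C^{2,\alpha}_\delta$ for some $\delta>0$.

We need the following known description of this space near a given point.

\begin{prop}[\cite{Biq,Lee2,And3}]\label{p:local}
Let $g_0$ be a filling of $\gamma_0$, and let $\gamma_z$, $z\in\R^n$, be a
smooth family of invariant metrics through $\gamma_0$. Let $\cN$ be the finite
dimensional space of invariant $L^2$ tensors in the kernel of
$\nabla^*\nabla-2\mathring{\Rm}$, the linearized Einstein operator of $g_0$ in
Bianchi gauge.
\begin{enumerate}
\item There is a smooth map $\Theta$ from a neighbourhood of $0$ in
$\R^n\times\cN$ to $\cN$ whose zero set is homeomorphic, compatibly with the
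projections to $\R^n$, to a neighbourhood of $(0,g_0)$ in the space of pairs
$(z,g)$ with $g$ a filling of $\gamma_z$.
\item If the family contains sufficiently many directions, then $d\Theta_0$
maps $\R^n$ onto $\cN$. A given set of directions has this property on an open
set of fillings.
\item For the hyperbolic metric, $\cN=0$.
\end{enumerate}
\end{prop}

This is the structure theorem of Anderson~\cite{And3}, which holds when
$\pi_1(X,\del X)=0$, written in finite dimensional form. Its second part rests
on unique continuation from infinity (see also~\cite{Biq2}). We comment on two
points of its use here.

First, the weight is immaterial. A metric close to $g_0$ in
$C^{2,\alpha}_\delta$ can be put in Bianchi gauge~\cite{Biq}. The linearized
operator is Fredholm of index zero, with the same kernel, for all
$0<\delta<3$~\cite{Lee2}. Relative to a background solving the Einstein
equation to order $x^3$, the gauged equation allows the decay rate of a
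solution to be doubled repeatedly, until it exceeds $2$. The solution then has
a $C^2$ compactification, and hence a smooth one by the theorem of
Chru\'sciel, Delay, Lee and Skinner~\cite{CDLS}. Thus all weights give the same
local family of solutions. The same argument shows that an Einstein metric with
$g-g_\gamma\in C^{2,\alpha}_\delta$ near infinity is Poincar\'e--Einstein.

Second, the gauge and the finite dimensional reduction are equivariant. The
derivative $d\Theta_0$ is given by an invariant pairing between $\cN$ and
variations of $\gamma_0$. An invariant tensor which pairs nontrivially with
some variation also pairs nontrivially with its average over $\G$. So invariant
variations suffice in (2).

\subsection{Compactness}

We write $Y(\gamma)$ for the Yamabe constant, normalized so that the round
sphere has $Y_0=6(2\pi^2)^{2/3}$. Testing~\eqref{sub} against $\ph_p$ recovers
the inequality of~\cite{LQS}:
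\begin{equation}\label{LQS}
\theta(p)\ge\bigl(Y(\gamma)/Y_0\bigr)^{3/2}\qquad\text{if }Y(\gamma)>0.
\end{equation}

\begin{prop}\label{p:compact}
Let $g_j$ be fillings of metrics $\gamma_j$ converging smoothly to $\gamma$.
If $\G=\T$, or if $Y(\gamma)>0$, then a subsequence converges to a filling of
$\gamma$.
\end{prop}

\begin{proof}
Theorem~\ref{thm:collar} supplies uniform collars. The depth is bounded, by
Proposition~\ref{p:depth} in the first case, and by~\eqref{energy}
and~\eqref{LQS} in the second. Hence the cores have bounded diameter. By
Bishop--Gromov, they are uniformly noncollapsed.

We claim that the curvature is bounded; the argument is the topological one
used in~\cite{CG}. Otherwise, rescaling at points of maximal curvature produces
a complete nonflat Ricci-flat manifold, with Euclidean volume growth and,
by~\eqref{energy}, curvature in $L^2$. By~\cite{BKN} it is asymptotically
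locally Euclidean, with one end modelled on $\R^4/\Gamma$. The group $\Gamma$
is nontrivial, by the equality case of Bishop's inequality. A large compact
part $V$, with boundary $S^3/\Gamma$, embeds in $B^4\subset S^4$. The
Mayer--Vietoris sequence shows that $V$ is rationally acyclic, so its Euler
characteristic is $1$ and its signature is $0$. The Hitchin--Thorpe inequality
for such manifolds~\cite{Nak} therefore gives
\[
1-|\Gamma|^{-1}\ge\tfrac32\,|\eta(S^3/\Gamma)|,
\]
where $\eta$ denotes the eta invariant.

Crisp and Hillman~\cite{CH} proved that the only nontrivial spherical space
forms which embed in $S^4$ have $\Gamma$ the quaternion group or the binary
icosahedral group. For these, $|\eta|$ is $\frac34$ and $\frac{361}{180}$
respectively, as one reads off from the equality case for the hyperk\"ahler
spaces of types $D_4$ and $E_8$. Both values violate the inequality, which
proves the claim.

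A subsequence now converges smoothly on compact sets, in the sense of Cheeger
and Gromov. We may choose the diffeomorphisms to be equivariant, and to agree
on the collar with those of Theorem~\ref{thm:collar}. The estimates of that
theorem give convergence in $C^{2,\alpha}_{\delta/2}$ on the collar. As
explained in section~\ref{s:local}, the limit is Poincar\'e--Einstein with
conformal infinity $[\gamma]$, and for large $j$ the metrics $g_j$ belong to
its local family of solutions. In particular the limit lives on the same
compact manifold, and so is a filling.
\end{proof}

\subsection{The Dirichlet problem}

\begin{thm}\label{thm:main}
Let $\gamma$ be a smooth metric on $S^3$.
\begin{enumerate}
\item If $\gamma$ is $\T$-invariant, then $[\gamma]$ is the conformal infinity
of a $\T$-invariant Poincar\'e--Einstein metric on $B^4$.
\item If $Y(\gamma)>0$, then $[\gamma]$ is the conformal infinity of a
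Poincar\'e--Einstein metric on $B^4$.
\end{enumerate}
In each case the set of such fillings is compact.
\end{thm}

\begin{proof}
Take $\G=\T$ in the first case and $\G$ trivial in the second. Compactness is
Proposition~\ref{p:compact}. For existence, join the round metric to $\gamma$
by a smooth path $\gamma_t$, $0\le t\le1$. In the first case we use linear
interpolation. In the second we first choose $\gamma$ in its conformal class to
have positive scalar curvature, and use a path of such metrics, which exists by
a theorem of Marques~\cite{Mar}.

The fillings over the path form a compact set. By
Proposition~\ref{p:local}(2), there are finitely many invariant tensors
$h_1,\ldots,h_n$ which give surjectivity at all of them. Put
\[
\gamma_{t,z}=\gamma_t+\sum_iz_ih_i,
\]
and let $\cM$ be the space of triples $(t,z,g)$ with $|z|<\eps$ and $g$ a
filling of $\gamma_{t,z}$. For small $\eps$, Proposition~\ref{p:compact} shows
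that the projection to $(t,z)$ is proper, and that $\cM$ is covered by finitely
many charts in which $\Theta$ is a submersion for each fixed $t$. Thus $\cM$ is
a manifold of dimension $n+1$, with boundary over $t=0$ and $t=1$. The
projection is smooth in each chart.

By~\eqref{LQS}, any filling of the round metric has $\theta=1$, and so is
hyperbolic. Properness and Proposition~\ref{p:local}(3) then show that
$\gamma_{0,z}$ has exactly one filling when $z$ is small.

By Sard's theorem, there are arbitrarily small $z$ for which the corresponding
fibre of $\cM$ is a compact $1$-manifold whose boundary is its part over
$t=0,1$. It has an even number of boundary points, exactly one of which lies
over $t=0$. Hence $\gamma_{1,z}$ has a filling. Letting $z\to0$ and applying
Proposition~\ref{p:compact} once more, we obtain a filling of $\gamma$.
\end{proof}

\subsection{Examples}

The metrics covered by Theorem~\ref{thm:main}(1) include all smooth metrics
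\[
\gamma=ds^2+\sum_{i,j}\gamma_{ij}(s)\,dt_i\,dt_j
\]
on $S^3$. Their Yamabe constants are not bounded below. For instance, the
Berger metric obtained by multiplying the lengths of the Hopf fibres of the
unit sphere by $c$ has constant scalar curvature $8-2c^2$. The Berger metrics
themselves were filled in~\cite{Ped}, and the theorem fills every toric
deformation of them, however large.

The proof applies without change to any closed subgroup $\G\subset O(4)$
containing $\T$, since the invariant metrics form a convex set. Taking
$\G=O(2)\times O(2)$, we find that every smooth metric
\[
ds^2+a(s)^2dt_1^2+b(s)^2dt_2^2
\]
on $S^3$ has a filling of the form $g_\Sigma+A^2dt_1^2+B^2dt_2^2$, which is
static with respect to both Killing fields.

\begin{rem}
Symmetry, or positivity of the Yamabe constant, entered the compactness proof
only to bound the depth. For arbitrary conformal structures on $S^3$,
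Theorem~\ref{thm:collar} and the proof of Proposition~\ref{p:compact} show that
a sequence of fillings with convergent boundary metrics can fail to subconverge
only if the diameters of the cores tend to infinity. We do not know whether
this can happen on the ball.
\end{rem}

\end{document}
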